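\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\renewcommand{\theithm}{\Alph{ithm}}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
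\newcommand{\fs}{\mathfrak{s}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\hb}{\mathrm{H}_{\mathrm{b}}}
\newcommand{\hc}{\mathrm{H}_{\mathrm{c}}}
\newcommand{\hcb}{\mathrm{H}_{\mathrm{cb}}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\bu}{\bullet}
\newcommand{\se}{\subseteq}
\newcommand{\sn}{\subsetneq}
\newcommand{\inv}{^{-1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Bounded cohomology over all local fields]{Levi subgroups and the bounded cohomology\\ of algebraic groups over all local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the continuous bounded cohomology of all connected semisimple Lie groups with finite centre, in all degrees, by a finite-dimensional complex built from Levi subgroups. With Monod's non-Archimedean vanishing theorem, this covers all algebraic groups over all local fields. Every continuous class of a semisimple group is bounded, as Dupont conjectured. Monod's isomorphism conjecture holds in rank one and in degrees at most four, but it fails for $\SL_3(\CC)$ in degree five.
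\end{abstract}

\maketitle

\section{Introduction}

Monod~\cite{Flatmates} proved that algebraic groups over non-Archimedean local fields have no bounded cohomology. We remove the restriction on the field.

\begin{ithm}[Algebraic groups]\label{ithm:algebraic}~\\
Let $\GG$ be an algebraic group over any local field $k$.

Then $\hcb^n(\GG(k))$ is finite-dimensional for all $n$, and it vanishes when $n$ exceeds the topological dimension of $\GG(k)$.
\end{ithm}

\noindent
Coefficients are real and trivial throughout. For non-Archimedean $k$ the dimension is zero and the statement is Monod's theorem, which we quote. For $\RR$ and $\CC$ the problem reduces to semisimple groups, and there we obtain an exact formula.

Let $G$ be a connected semisimple Lie group with finite centre, $X=G/K$ its symmetric space, $\fa$ a Cartan subspace and $W$ the Weyl group. Let $\sL$ be the finite set of intersections of root hyperplanes in $\fa$, including $\fa$ and $0$. For $V\in\sL$, write $G_V$ for the centraliser of $V$, which is a Levi subgroup, and put $A_V=\exp V$. The \textbf{Levi complex} is
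\begin{equation}\label{eq:E}
E^{j,m}=\Big(\bigoplus_{V_0\sn\cdots\sn V_j}\hc^m\big(G_{V_j}/A_{V_0}\big)\Big)^W,
\end{equation}
the sum being over chains in $\sL$, with the differential
\begin{equation}\label{eq:dE}
(\delta c)(V_0,\ldots,V_{j+1})=\sum_{i=0}^{j+1}(-1)^i c(V_0,\ldots,\widehat{V_i},\ldots,V_{j+1}).
\end{equation}
Here the first term is inflated, and the last one restricted, to $G_{V_{j+1}}/A_{V_0}$. (This is an instance of the cohomology of a poset in the sense of Baues--Wirsching~\cite{BW}.) By van Est's theorem, each summand in~\eqref{eq:E} is a finite-dimensional space of invariant alternating forms.

\begin{ithm}[Lie groups]\label{ithm:Lie}~\\
Let $G$ be a connected semisimple Lie group with finite centre. Then
\[
\hcb^n(G)\ \cong\ \bigoplus_{j+m=n}\hh^j(E^{\bu,m})\qquad\text{for all } n.
\]
The comparison map $\hcb^n(G)\to\hc^n(G)$ is evaluation at the chain $V_0=0$ on the summand $j=0$, and is zero on the others.

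In particular, $\hcb^n(G)$ is finite-dimensional and vanishes for $n>\dim X$.
\end{ithm}

\subsection*{Motivations}
Two conjectures have guided the subject. The first, which goes back to Dupont~\cite{Dupont79}, predicts that the comparison map of $G$ is onto. The second, Monod's Problem~A in~\cite{MonodICM}, predicts that it is an isomorphism.

Surjectivity was known in rank one~\cite{IY}, for primary characteristic classes~\cite{Gromov,Bucher}, for Hermitian groups and some others~\cite{HO12}, and in degrees close to $\dim X$ for most simple groups~\cite{LW}. Injectivity was known in degree two~\cite{BM99}, and in degree three for several families (see~\cite{Mengual,BS}). In degree four it was established for $\SL_2(\RR)$ by Hartnick--Ott~\cite{HO15} and for the real hyperbolic groups by Bucher--Savini~\cite{BS}. Most recently, Gu--Cheng--Qi~\cite{GCQ} added the complex symplectic and odd orthogonal groups, using work of Blatz. To our knowledge, $\hcb^n(G)$ had not been determined for any non-compact simple Lie group in any degree $n\geq5$. Even finite-dimensionality was an open question~\cite{CRH}.

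The Levi complex settles both conjectures.

\begin{ithm}[Comparison]\label{ithm:comparison}~\\
Let $G$ be a connected semisimple Lie group with finite centre. The comparison map $\hcb^n(G)\to\hc^n(G)$ is:
\begin{enumerate}[(i)]
\item surjective for all $n$;
\item bijective for $n\leq4$;
\item bijective for all $n$ if every simple factor of $G$ has real rank at most one, and also if $G=\SL_3(\RR)$;
\item not injective for $n=5$ if $G=\SL_d(\CC)$ with $d\geq3$, nor for $n=7$ if $G=\SL_d(\RR)$ with $d\geq4$.
\end{enumerate}
\end{ithm}

\noindent
For instance, $\hcb^n(\SL_2(\RR))=0$ for all $n\geq3$. On the other hand, we shall find that
\begin{equation}\label{eq:SL3}
\sum_n\dim\hcb^n\big(\SL_3(\CC)\big)\,t^n=1+t^3+2t^5+t^8,
\end{equation}
whereas $\hc^5(\SL_3(\CC))$ is a line. The extra class comes from the Levi subgroup $\GL_2(\CC)$: it is given by the product of the hyperbolic volume class with $\log|\det|$, viewed in $E^{1,4}$. It is reminiscent of the function $D(z)\log|z|$, with $D$ the Bloch--Wigner dilogarithm, which accompanies the trilogarithm in Goncharov's work~\cite{Goncharov}. We neither use nor prove a relation between the two.

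\subsection*{Arithmetic groups}
The invariance theorems of~\cite{MonodVT,Flatmates} express the bounded cohomology of an $S$-arithmetic group, below twice the total rank, as that of its Archimedean envelope. Our results therefore compute it in that range. As a sample, let $m>1$ be an integer with $\omega(m)$ distinct prime factors. It is shown in~\cite{Flatmates} that
\begin{equation}\label{eq:invariance}
\hb^n\big(\SL_d(\ZZ[1/m])\big)\cong\hcb^n\big(\SL_d(\RR)\big)\qquad\text{for } n<2(d-1)(\omega(m)+1).
\end{equation}

\begin{icor}[Discrete groups]\label{icor:discrete}~
\begin{enumerate}[(i)]
\item For $n>0$ in the range~\eqref{eq:invariance} and $d=2,3$, the space $\hb^n(\SL_d(\ZZ[1/m]))$ is a line if $(d,n)$ is $(2,2)$ or $(3,5)$, and is zero otherwise.
\item For $d\geq4$, every lattice in $\SL_d(\RR)$, such as $\SL_d(\ZZ)$, has a non-zero bounded class of degree seven that is trivial in ordinary cohomology.
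\end{enumerate}
\end{icor}

\subsection*{Flats and our approach}
We start from the strategy of Bucher--Monod~\cite{BucherMonod} and Monod~\cite{Flatmates}, which is to retain only the tuples lying in a common flat. In a symmetric space we must allow tuples lying \emph{near} a flat. Section~\ref{sec:flatmates} proves that it suffices to control cochains on those. The inductive filling used there is a version of Monod's support control.

In a building, the proof would end here, since apartments have amenable stabilisers. In a symmetric space, tuples near a flat still carry cohomology. We filter them by the dimension of the singular flat that they are close to. The main step, in Section~\ref{sec:excision}, shows that each layer of this filtration can be computed inside a Levi subgroup. The reason is that two flats which stay close along a long regular segment are exponentially close to being parallel in its middle. Hence the errors made in subdividing a large simplex form a geometric series, as they do for volumes in negative curvature~\cite{IY}. Section~\ref{sec:levi} assembles the layers, and Section~\ref{sec:comparison} analyses the Levi complex.

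\section{Controlled cochains}

\subsection{Notation}
Dividing $G$ by the compact kernel of its action on $X$ changes none of the objects in Theorem~\ref{ithm:Lie}. So we assume this action faithful in the proof of that theorem. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, $o\in X$ the base point, $\Sigma$ the system of restricted roots and $r=\dim\fa$. The metric comes from the Killing form. We refer to~\cite{Knapp} for structure theory.

For $V\in\sL$, let $K_V$, $\fg_V$, $\fp_V$ be the centralisers of $V$ in $K$, $\fg$, $\fp$. Put $X_V=G_Vo$ and $F_V=A_Vo$; both are totally geodesic. If $U\se V$ is in $\sL$, then $A_U$ is central in $G_V$ and translates a Euclidean factor of $X_V$. Thus
\begin{equation}\label{eq:product}
X_V/A_U\cong (V/U)\times X_V/A_V.
\end{equation}
A \textbf{$d$-flat} will always mean a set $gF_V$ with $g\in G$, $V\in\sL$ and $\dim V=d$. Let $\sF_d$ be the space of $d$-flats, a finite union of $G$-orbits. For $d<r$, every $d$-flat lies in a $(d+1)$-flat.

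We use the following standard facts. The metric of $X$ is convex, and nearest-point projections to closed convex sets are $1$-Lipschitz. The vector-valued distance $X\times X\to\fa/W$ is $1$-Lipschitz in each variable~\cite[Lem.~2.3]{Kassel}. Finally, for $V,V'\in\sL$,
\begin{equation}\label{eq:fusion}
\Ad(g)V=V'\quad\Longrightarrow\quad g\in N_K(\fa)\,G_V.
\end{equation}

A \textbf{$p$-chain} is a finite linear combination of ordered tuples $\sigma=(x_0,\ldots,x_p)$. Chains carry the usual boundary $\partial$ and the $\ell^1$-norm, and $b*\sigma$ denotes $(b,x_0,\ldots,x_p)$. Two maps $\phi,\psi$ on points induce chain maps that are homotopic through the \textbf{prism}
\[
\sigma\longmapsto\sum_{i=0}^p(-1)^i(\phi x_0,\ldots,\phi x_i,\psi x_i,\ldots,\psi x_p).
\]

\subsection{Gauges}
Let $Y$ be one of the spaces $X_V/A_U$, acted on by $G_V$. This includes $X$ and every $X_V$. A \textbf{gauge} on $Y$ is an invariant function $\rho\geq0$ of non-empty finite subsets which is monotone for inclusion and Lipschitz for the Hausdorff distance. We evaluate gauges on tuples through their underlying sets.

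Let $C^p(\rho)$ be the space of invariant Borel functions on $Y^{p+1}$ that are bounded on $\{\rho\leq R\}$ for every $R$. These spaces form a complex $C(\rho)$ under the usual coboundary. The functions that are moreover Lipschitz on each $\{\rho\leq R\}$ form a subcomplex $C_\Lip(\rho)$.

\begin{lem}\label{lem:smooth}
The inclusions of $C_\Lip(\rho)$ and of the subcomplex of continuous cochains into $C(\rho)$ are homotopy equivalences.
\end{lem}

\begin{proof}
Let $\mu_x$ be the probability measure given by a fixed smooth radial density supported in the unit ball at $x$. Extend cochains to tuples of probability measures by iterated integration. Then $f\mapsto f(\mu_{x_0},\ldots,\mu_{x_p})$ is a cochain map. It is homotopic to the identity through the prism between $x\mapsto x$ and $x\mapsto\mu_x$. Only tuples within Hausdorff distance $1$ of the given one are involved, and $x\mapsto\mu_x$ is Lipschitz in total variation. Hence this map takes values in $C_\Lip(\rho)$, and the homotopy preserves each of the three complexes.
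\end{proof}

Let $C_b$ be the complex associated with the zero gauge on $X$. By Lemma~\ref{lem:smooth} and~\cite[\S7.4]{MonodBook}, it computes $\hcb^\bu(G)$. We also use on $X$ the gauges
\[
\tau_d(\sigma)=\min_{F\in\sF_d}\max_i\dist(x_i,F),\qquad\text{with}\quad C_d=C(\tau_d).
\]
Since $\tau_d\leq\tau_{d-1}$, we have inclusions
\begin{equation}\label{eq:filtration}
C_b\se C_r\se C_{r-1}\se\cdots\se C_0.
\end{equation}
The last complex consists of the locally bounded cochains. It computes $\hc^\bu(G)$, and the inclusion $C_b\se C_0$ induces the comparison map.

For $U\se V$ in $\sL$ and $\sigma$ in $X_V$, let $\rho_U(\sigma)$ be the diameter of the image of $\sigma$ in $X_V/A_U$. Write $C(U,V)$ for the complex $C(\rho_U)$ on $X_V$. Since $A_Ux_0$ is a flat, we have
\begin{equation}\label{eq:tau-rho}
\tau_d\leq\rho_U\qquad\text{whenever }\dim U\leq d.
\end{equation}
Let $\Omega^m(U,V)$ be the space of $K_V$-invariant alternating $m$-forms on $\fp_V/U$. These are the $G_V$-invariant differential forms on $X_V/A_U$. They are all closed, and $\Omega^m(U,V)=\hc^m(G_V/A_U)$. We pull them back to $X_V$. If $U'\se U\se V\se V'$, restriction gives maps $C(U,V)\to C(U',V')$ and $\Omega(U,V)\to\Omega(U',V')$.

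\begin{lem}\label{lem:vanEst}
Integration over geodesic simplices is a quasi-isomorphism $\Omega(U,V)\to C(U,V)$. It commutes with restrictions and with $N_K(\fa)$.
\end{lem}

\begin{proof}
Geodesic simplices are defined by iterated coning. They are compatible with totally geodesic inclusions and with projections to factors, which gives the naturality. Integration is a quasi-isomorphism from $\Omega(U,V)$ to the continuous invariant cochains on $X_V/A_U$: this is van Est's theorem in Dupont's form~\cite{Dupont76,Guichardet}. By Lemma~\ref{lem:smooth}, it remains to see that the cochains pulled back from $X_V/A_U$ form a deformation retract of $C_\Lip(\rho_U)$.

Fix an invariant mean on $\ell^\infty(A_U)$ and let $\mu_x$ be its image under $a\mapsto ax$. This mean depends only on the orbit $A_Ux$, and is $G_V$-equivariant in $x$ because $A_U$ is central. Use the formulas of the previous proof, always taking iterated means from the last variable to the first. Moving points along $A_U$-orbits does not change $\rho_U$, and $A_U$ acts by isometries. So both the retraction and the homotopy preserve $C_\Lip(\rho_U)$.
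\end{proof}

\subsection{Subdivision}\label{sec:subdivision}
Suppose that a Euclidean space is decomposed into the relatively open cells of a locally finite convex polyhedral complex. A tuple $\sigma$ defines an affine map from the standard simplex $\Delta^p$ onto $\conv\sigma$. The preimages of the cells, intersected with the open faces, decompose $\Delta^p$. Take the barycentric subdivision of this decomposition, using centroids, and let $S\sigma$ be the image of its fundamental chain.

The construction is compatible with faces, so $S$ is a chain map, equal to the identity in degree zero. Each tuple of $S\sigma$ lies in the closure of $\Theta\cap\conv\sigma$ for some cell $\Theta$. Given any choice of points $b_\sigma\in\conv\sigma$, the recursion
\begin{equation}\label{eq:h}
h\sigma=b_\sigma*(\sigma-S\sigma-h\partial\sigma),\qquad h=0\text{ in degree zero},
\end{equation}
defines chains $h\sigma$ supported in $\conv\sigma$ with $\partial h+h\partial=1-S$.

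\section{Flatmates in symmetric spaces}\label{sec:flatmates}

\begin{thm}\label{thm:flatmates}
The inclusion $C_b\se C_r$ is a quasi-isomorphism.
\end{thm}

Fix a minimal parabolic subgroup $P=Z_K(\fa)AN$, where $A=\exp\fa$. Call the flats $nAo$, with $n\in N$, \textbf{vertical}.

\begin{lem}\label{lem:vertical}
There is a constant $c$ with the following property. Every $r$-flat is the union of at most $|W|$ closed convex polyhedra, each defined by at most $|\Sigma|$ affine inequalities and lying within distance $c$ of a vertical flat.
\end{lem}

\begin{proof}
Represent $W$ in $N_K(\fa)$ and put $\fn_w=\Ad(w)\overline{\fn}$, where $\overline\fn$ is opposite to the Lie algebra of $N$. The charts $\fn_w\ni Y\mapsto\exp(Y)wP$ cover the compact space $G/P$. So there is $b>0$ such that $G/P$ is already covered by the images of the boxes on which all root components satisfy $\|Y_\alpha\|\leq b$.

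Consider the flat $gAo$. For each $w$ such that $g\inv P$ lies in the corresponding chart, write $g\inv P=\exp(Y^w)wP$ and put
\[
D_w=\big\{v\in\fa: e^{-\alpha(v)}\|Y^w_\alpha\|\leq b\text{ for all }\alpha\big\}.
\]
Given $v\in\fa$, we have $e^{-v}g\inv P=\exp(Y)wP$ for some $w$ and some $Y$ in the box. Then $Y^w=\Ad(e^v)Y$, so $v\in D_w$. Thus the polyhedra $D_w$ cover $\fa$.

For $v\in D_w$, the point $g\exp(Y^w)e^vo=ge^v\exp(\Ad(e^{-v})Y^w)o$ is at uniformly bounded distance from $ge^vo$. It lies on the flat $g\exp(Y^w)Ao$, which is vertical because $g\exp(Y^w)w\in P$.
\end{proof}

\begin{prop}\label{prop:filling}
For all $p$ and $m$ there is $m'$ with the following property. Let $z$ be a reduced integral $p$-cycle of norm at most $m$ whose tuples satisfy $\tau_r\leq R$. Then $z$ bounds an integral chain of norm at most $m'$ whose tuples satisfy $\tau_r\leq R+c+1$.
\end{prop}

\begin{proof}
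Let $\Delta$ be a Euclidean simplex with one vertex for each of the at most $m(p+1)$ points occurring in $z$. Let $\psi\colon\Delta\to X$ be the geodesic simplex on these points, and lift $z$ to a cycle $\widehat z$ on the vertices of $\Delta$.

For each tuple $\sigma$ of $z$, choose an $r$-flat $F_\sigma$ within distance $R$ of its points. Let $\Delta_\sigma$ be the face spanned by $\sigma$, and $\psi_\sigma\colon\Delta_\sigma\to F_\sigma$ the affine map sending the vertices to the projections of these points. By convexity, $\dist(\psi,\psi_\sigma)\leq R$ on $\Delta_\sigma$. Pull back by $\psi_\sigma$ the affine functions that Lemma~\ref{lem:vertical} provides on $F_\sigma$, and extend them affinely to the span of $\Delta$. Do this for all $\sigma$, and decompose that span according to the signs of all these functions.

Let $S$ and $h$ be as in \S\ref{sec:subdivision} and put $z'=\psi S\widehat z$. Then $z-z'=\partial\psi h\widehat z$. The norms of $z'$ and $\psi h\widehat z$ are bounded in terms of $p$ and $m$, since the number of affine functions is. Each tuple of $\psi h\widehat z$ lies within $R$ of some $F_\sigma$. Each tuple of $S\widehat z$ is sent by some $\psi_\sigma$ into a single polyhedron. Hence each tuple of $z'$ lies within $R+c$ of a vertical flat.

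Choose $Z$ in the open positive chamber and define $\Phi_t(nao)=nae^{tZ}o$ for $n\in N$, $a\in A$, $t\geq0$. The orbits of this flow are mutually asymptotic geodesic rays of equal speed, so $\Phi_t$ is $1$-Lipschitz. It also preserves every vertical flat. Therefore the prism between $z'$ and $\Phi_tz'$ satisfies $\tau_r\leq R+c$. Since $e^{-tZ}$ contracts $N$, all points of $\Phi_tz'$ lie within distance $1$ of $Ao$ when $t$ is large. We fill $\Phi_tz'$ by $o*\Phi_tz'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flatmates}]
Choose a torsion-free cocompact lattice $\Gamma<G$, which exists by~\cite{Borel}. It acts freely on $X$. We define $\Gamma$-equivariant maps $\varphi,H$ from chains on $\Gamma o$ to chains on $X$, by induction on the degree and on representatives of the orbits of tuples. In degree zero, $\varphi=1$ and $H=0$. In degree $p>0$, Proposition~\ref{prop:filling} gives a chain $\varphi\sigma$ filling $\varphi\partial\sigma$, and then a chain $H\sigma$ filling $\sigma-\varphi\sigma-H\partial\sigma$.

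Thus $\varphi$ is a chain map and $\partial H+H\partial=1-\varphi$. There are constants $c_p$ such that $\varphi\sigma$ and $H\sigma$ have norm at most $c_p$, the tuples of $\varphi\sigma$ satisfy $\tau_r\leq c_p$, and those of $H\sigma$ satisfy $\tau_r\leq\tau_r(\sigma)+c_p$.

Let $\nu\colon X\to\Gamma o$ be a $\Gamma$-equivariant Borel map at bounded distance from the identity. Precompose $\varphi$ and $H$ with $\nu$, and add to $H$ the prism between $\nu$ and the identity. We obtain maps with the same properties on all chains of $X$. For $f\in C_r$, define
\[
\varphi^*f(\sigma)=\int_{\Gamma\backslash G}f(\varphi(g\sigma))\,dg,\qquad H^*f(\sigma)=\int_{\Gamma\backslash G}f(H(g\sigma))\,dg,
\]
using the invariant probability measure. These are $G$-invariant Borel functions, and $H^*$ is a homotopy between $\varphi^*$ and the identity. The estimates show that $\varphi^*C_r\se C_b$ and that $H^*$ preserves both $C_b$ and $C_r$. Hence $C_r/C_b$ is contractible.
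\end{proof}

\section{Excision}\label{sec:excision}

Fix $1\leq d\leq r$. For $V\in\sL$ of dimension $d$, consider on $X_V$ the gauge $\rho^\flat=\min_{U\sn V}\rho_U$, where $U$ ranges over $\sL$. Put
\[
C^\flat(V)=C(\rho^\flat)=\bigcap_{U\sn V}C(U,V)\ \supseteq\ C(V,V)
\]
and
\[
L=\Big(\bigoplus_{\dim V=d}C(V,V)\Big)^W,\qquad L^\flat=\Big(\bigoplus_{\dim V=d}C^\flat(V)\Big)^W.
\]
By~\eqref{eq:tau-rho}, restriction to the spaces $X_V$ maps $C_d$ to $L$ and $C_{d-1}$ to $L^\flat$.

\begin{thm}\label{thm:excision}
Restriction induces a quasi-isomorphism $C_{d-1}/C_d\to L^\flat/L$.
\end{thm}

\subsection{Nearly parallel flats}
For a flat $F=gF_V$, let $\xi_F\in\End\fg$ be the Killing-orthogonal projection onto $\Ad(g)V$, the algebra of transvections along $F$. Write $\xi_V$ when $F=F_V$. The map $F\mapsto\xi_F$ is equivariant for the conjugation action on $\End\fg$. Call $F$ and $F'$ \textbf{parallel} if $\xi_F=\xi_{F'}$. The flats $A_Vx$ with $x\in X_V$ are all parallel.

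The Cartan involution at $x\in X$ defines a Euclidean norm $\|\cdot\|_x$ on $\fg$, and hence on $\End\fg$. These norms are equivariant in $x$, and change by a bounded factor when $x$ moves a bounded distance. We have $\dist(\exp(u)x,x)\leq\|u\|_x$ for $u\in\fg$. If $u_\lambda$ are the components of $u$ in the weight spaces of $V$, in $\fg$ or in $\End\fg$, then
\begin{equation}\label{eq:weights}
\|u\|_{e^vo}^2=\sum_\lambda e^{-2\lambda(v)}\|u_\lambda\|_o^2\qquad(v\in V).
\end{equation}
In particular, $x\mapsto\|u\|_x^2$ is convex on $F_V$.

Let $\fq_V$ be the sum of the root spaces $\fg_\alpha$ with $\alpha|_V\neq0$. It is a complement to $\fg_V$, which is the Lie algebra of the stabiliser of $\xi_V$. The inverse function theorem gives two facts.
\begin{enumerate}[(a)]
\item There are $\eps_0>0$ and $c_0\geq1$ such that, for $x\in F_V$ and $u\in\fq_V$ with $\|u\|_x\leq\eps_0$,
\[
c_0\inv\|u\|_x\leq\|\exp(u)\xi_V-\xi_V\|_x\leq c_0\|u\|_x.
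\]
(The case $x=o$ implies the general case, since $A_V$ fixes $\xi_V$ and preserves $\fq_V$.)
\item If $g_n\to g$ in $G$ and $g\xi_{V'}=\xi_V$, then for large $n$ we have $g_n\xi_{V'}=\exp(u_n)\xi_V$ with $u_n\to0$ in $\fq_V$.
\end{enumerate}

\begin{lem}\label{lem:parallel}
For every $R$ there are $\eps_1,c_1>0$ with the following property. Suppose that $\sigma$ lies within distance $R$ of each of $F,F'\in\sF_d$, and that $\eps=\max_i\|\xi_F-\xi_{F'}\|_{x_i}$ is at most $\eps_1$. Then there is $g\in G$ with $g\xi_F=\xi_{F'}$ and $\dist(gx_i,x_i)\leq c_1\eps$ for all $i$.
\end{lem}

\begin{proof}
We may assume $F=F_V$. It suffices to find $u\in\fq_V$ with $\exp(u)\xi_V=\xi_{F'}$ and $\|u\|_{x_i}=O(\eps)$. Projecting $\sigma$ to $F$ changes all norms by bounded factors and at most doubles $R$. So we may also assume $\sigma\se F_V$ and $x_0=o$.

Now $F'=g'F_{V'}$ with $g'$ in a fixed compact set. By~(b) and compactness, if $\eps_1$ is small then $\xi_{F'}=\exp(u)\xi_V$ with $\|u\|_o<\eps_0$. Assume also $c_0\eps_1<\eps_0$. By convexity, $\|\xi_F-\xi_{F'}\|_x\leq\eps$ on $\conv\sigma$. By~(a), the function $\|u\|_x$ never takes the value $\eps_0$ on this connected set. It therefore stays below $\eps_0$, and~(a) gives $\|u\|_x\leq c_0\eps$.
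\end{proof}

A segment in $gF_V$ is \textbf{$T$-regular} if its end points are $ge^{w\pm v}o$ with $v,w\in V$ and $|\alpha(v)|\geq T$ for every root $\alpha$ that does not vanish on $V$.

\begin{lem}\label{lem:wide}
Let $\dim V=d$. If a convex set $\Theta\se F_V$ contains no $T$-regular segment, then $\rho^\flat=O(T)$ on the tuples in $\Theta$. Hence also $\tau_{d-1}=O(T)$ on them.
\end{lem}

\begin{proof}
Identify $F_V$ with $V$, and let $m$ be the number of roots not vanishing on $V$. Suppose that each of them varies by more than $2m^2T$ on $\Theta$. Choose $v_\alpha$ in the symmetric convex set $\frac12(\Theta-\Theta)$ with $\alpha(v_\alpha)>m^2T$. Put $v=\frac1m\sum_\alpha t_\alpha v_\alpha$, with the $t_\alpha$ independent and uniform in $[-1,1]$. Each event $|\alpha(v)|<T$ has probability less than $1/m$. So some $v\in\frac12(\Theta-\Theta)$ avoids them all, which gives a $T$-regular segment.

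Thus some root $\alpha$ with $\alpha|_V\neq0$ varies by at most $2m^2T$ on $\Theta$. Then $\rho_U=O(T)$ for $U=V\cap\ker\alpha$.
\end{proof}

\begin{lem}\label{lem:regular}
For all $R$ and $s$ there is $T$ with the following property. Let $F\in\sF_d$ and $F'\in\sF_{d'}$ with $d'\leq d$. If a $T$-regular segment $I$ of $F$ lies within distance $R$ of $F'$, then $d'=d$ and
\[
\max_{x\in I}\|\xi_F-\xi_{F'}\|_x\ \geq\ s\min_{x\in I}\|\xi_F-\xi_{F'}\|_x.
\]
\end{lem}

\begin{proof}
We may assume that $F=F_V$ and that $I$ has end points $e^{\pm v}o$. Write their projections to $F'$ as $ge^{\pm v'}o$, where $F'=gF_{V'}$ and $v'\in V'$. By convexity, $\dist(go,o)\leq R$. Compare the vector-valued lengths of the two segments. After changing $(g,V',v')$ by an element of $N_K(\fa)$, we get $\|v-v'\|\leq R$. A root vanishing on $V'$ is then $O(R)$ on $v$, so for large $T$ it vanishes on $V$. Hence $V\se V'$, so that $V=V'$ and $d=d'$.

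Suppose that the inequality fails along a sequence with $T\to\infty$. Passing to a subsequence, $V$ is fixed and $g$ converges to some $g_\infty$. Since $g$ moves the points $e^{\pm v}o$ by at most $2R$, the elements $e^{\mp v}ge^{\pm v}$ remain bounded. For $Y\in\fg_V$, the vectors $\Ad(e^{\mp v})\Ad(g)Y$ are therefore bounded, and so the $\fq_V$-component of $\Ad(g)Y$ is $O(e^{-T})$. Thus $g_\infty$ normalises $\fg_V$. It then normalises $V$, which is the set of real-diagonalisable elements in the centre of $\fg_V$.

By~(b), $\xi_{F'}=\exp(u)\xi_V$ with $u\in\fq_V$ and $\|u\|_o\to0$. We have $u\neq0$ since the inequality fails. By~\eqref{eq:weights}, $\|u\|_x\geq\frac12e^T\|u\|_o$ at one end point $x$ of $I$. So there is $x\in I$ with $\|u\|_x=\min(\eps_0,\frac12e^T\|u\|_o)$. By~(a), the ratio of the values of $\|\xi_F-\xi_{F'}\|$ at $x$ and at $o$ is at least $c_0^{-2}\min(\eps_0/\|u\|_o,\frac12e^T)$. This tends to infinity, a contradiction.
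\end{proof}

\begin{cor}\label{cor:thin}
Let $\dim V=d$. On a set of tuples in $X_V$, the gauge $\rho^\flat$ is bounded if and only if both $\rho_V$ and $\tau_{d-1}$ are bounded.
\end{cor}

\begin{proof}
We have $\rho_V,\tau_{d-1}\leq\rho^\flat$. Conversely, suppose $\rho_V(\sigma),\tau_{d-1}(\sigma)\leq R$. Translating by $G_V$, we may assume that $\sigma$ lies within $R$ of $F_V$. The convex hull of its projection to $F_V$ lies within $2R$ of a $(d-1)$-flat. By Lemma~\ref{lem:regular} it contains no $T$-regular segment, for some $T$ depending only on $R$. Now apply Lemma~\ref{lem:wide}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:excision}}
A \textbf{configuration} is a point $(\sigma;F_0,\ldots,F_q)$ of $X^{p+1}\times\sF_d^{q+1}$. A set of configurations is \textbf{controlled} if all $\dist(x_i,F_j)$ are uniformly bounded on it. It is \textbf{thin} if moreover $\tau_{d-1}(\sigma)$ is bounded on it. The \textbf{defect} of a configuration is
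\[
\eps(\sigma;F_\bu)=\max_{i,j,j'}\|\xi_{F_j}-\xi_{F_{j'}}\|_{x_i}.
\]
It is bounded on controlled sets, and does not increase when entries are deleted.

Let $B^{p,q}$ be the space of $G$-invariant Borel functions of configurations that are bounded on every controlled set. Let $J^{p,q}\se B^{p,q}$ consist of those that are $O(\eps)$ on every controlled set. Thus the elements of $J$ vanish when all the $F_j$ are parallel, and $J^{p,0}=0$. Deleting points and deleting flats gives coboundaries $\delta'$ and $\delta''$. We write $B$ and $J$ also for the total complexes, with differential $\delta'+(-1)^p\delta''$.

Replacing ``controlled'' by ``thin'' defines larger complexes $B^\flat$ and $J^\flat$. We write $C=C_d$ and $C^\flat=C_{d-1}$. Steps 1--3 below hold verbatim with $\flat$ added to every complex.

\medskip\noindent\emph{Step 1: the map $\iota\colon C\to B$, given by $\iota f(\sigma;F)=f(\sigma)$, is a quasi-isomorphism.}

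The stabiliser of a $d$-flat is a compact extension of a vector group, so it is unimodular. Hence $\sF_d$ carries an invariant Radon measure of full support. Let $\mu_\sigma$ be its normalised restriction to the set of $F$ with $\max_i\dist(x_i,F)<\tau_d(\sigma)+1$. This set is open, non-empty and relatively compact. Integrating the variable $F_0$ against $\mu_\sigma$ is a contraction of
\[
0\lra C^p\lra B^{p,0}\lra B^{p,1}\lra\cdots,
\]
because inserting such a flat preserves controlled sets and thin sets.

\medskip\noindent\emph{Step 2: restriction factors through $B$.}

For $f=(f^{p,q})$ of total degree $n$ and $x_0,\ldots,x_n\in X_V$, put
\[
(\kappa f)_V(x_0,\ldots,x_n)=\sum_{p=0}^n f^{p,n-p}(x_0,\ldots,x_p;A_Vx_p,\ldots,A_Vx_n).
\]
This is the Alexander--Whitney formula, so it defines a cochain map. We have $\dist(x_i,A_Vx_j)\leq\rho_V(\sigma)$, and $\tau_{d-1}\leq\rho^\flat$. Therefore $\kappa$ maps $B$ to $L$ and $B^\flat$ to $L^\flat$. The composition $\kappa\iota$ is the restriction map. Moreover $\kappa J=0$, since the flats $A_Vx_j$ are parallel.

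\medskip\noindent\emph{Step 3: a subcomplex $D$ with $J\se D\se B$ such that $\kappa\colon D/J\to L$ is a quasi-isomorphism.}

Let $Q^p\se B^{p,0}$ consist of the functions $b(\sigma;F)$ that depend on $F$ only through $\xi_F$ and are uniformly Lipschitz in $\sigma$ on every controlled set. Note that $\iota C_\Lip\se Q$ and $\delta'Q\se Q$.

We claim that $\delta''Q\se J$. Let $(\sigma;F,F')$ range over a controlled set and let $\eps$ be its defect. If $\eps\leq\eps_1$, take $g$ from Lemma~\ref{lem:parallel}. Then
\[
b(\sigma;F')=b(\sigma;gF)=b(g\inv\sigma;F),
\]
and this differs from $b(\sigma;F)$ by $O(\eps)$. If $\eps>\eps_1$, the boundedness of $b$ gives the same estimate. This proves the claim. So $D=Q\oplus J$ is a subcomplex of $B$, and $D/J=(Q,\delta')$.

On $Q$ we have $(\kappa b)_V(\sigma)=b(\sigma;F_V)=b(\sigma;A_Vx_0)$. Hence $\kappa b$ lies in the Lipschitz subcomplex $L_\Lip$. Conversely, let $z\in L_\Lip$. For $F=gF_V$, let $\pi_F$ be the nearest-point projection onto $gX_V$ and put
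\[
\widetilde z(\sigma;F)=z_V(g\inv\pi_F\sigma).
\]
By~\eqref{eq:fusion} and $W$-invariance, this is well defined and depends on $F$ only through $\xi_F$. The map $\pi_F$ is $1$-Lipschitz, and moves each point by at most its distance to $F$. Hence $\widetilde z\in Q$; in the $\flat$ case this uses Corollary~\ref{cor:thin}.

We have $\kappa\widetilde z=z$ and $\widetilde{\kappa b}(\sigma;F)=b(\pi_F\sigma;F)$. The prism between $\pi_F$ and the identity preserves $Q$. So $Q\to L_\Lip$ is a homotopy equivalence, and Lemma~\ref{lem:smooth} completes this step.

\medskip\noindent\emph{Step 4: the complex $J^\flat/J$ is acyclic.}

It suffices to contract $J^{\flat,\bu,q}/J^{\bu,q}$ for each fixed $q$. Let $F_0,\ldots,F_q$ be $d$-flats that are not all parallel. Decompose each $\xi_{F_j}-\xi_{F_0}$ according to the weights $\lambda$ of the transvections along $F_0$. For each non-zero component, put
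\[
\ell_{j,\lambda}(x)=\log\big\|(\xi_{F_j}-\xi_{F_0})_\lambda\big\|_x\qquad(x\in F_0).
\]
By~\eqref{eq:weights} these functions are affine, and their number is bounded in terms of $q$. Their maximum $\phi$ is convex, and $e^{\phi(x)}$ is comparable to $\eps(x;F_\bu)$ with constants depending only on $G$.

Decompose $F_0$ according to the signs of all the differences $\ell_{j,\lambda}-\ell_{j',\lambda'}$ and the position of $\phi$ relative to the integers. Let $S$ be the corresponding subdivision operator. Define $h$ by~\eqref{eq:h}, choosing for $b_\sigma$ a point where $\phi$ is \emph{minimal} on $\conv\sigma$. To be canonical, take the image of the centroid of the minimum set in $\Delta^p$. Then $S$ and $h$ depend $G$-equivariantly on the configuration. The dependence is Borel: the configurations split into countably many Borel sets on which the combinatorics is constant and the vertices vary continuously.

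Give chains in $F_0$ the weighted norm
\[
\Big\|\sum a_\sigma\sigma\Big\|_\phi=\sum|a_\sigma|\exp\big(\max_\sigma\phi\big).
\]
Each tuple of $S\sigma$ lies in a slab $\{n\leq\phi\leq n+1\}$ with $n\in\ZZ$ and $n\leq\max_\sigma\phi$. The number of tuples in each slab is bounded in terms of $p$ and $q$. Summing a geometric series, we find
\begin{equation}\label{eq:geometric}
\|S\sigma\|_\phi\leq c_{p,q}\|\sigma\|_\phi.
\end{equation}
By the choice of $b_\sigma$, coning with it does not increase the weighted norm of a chain in $\conv\sigma$. Induction on $p$ therefore gives the estimate~\eqref{eq:geometric} for $h\sigma$ as well.

Now let $\sigma$ be any tuple in $X$ and let $\pi$ be the projection onto $F_0$. Let $H$ be the sum of $h\pi$ and the prism between $\pi$ and the identity, so that $\partial H+H\partial=1-S\pi$. Suppose that all $\dist(x_i,F_j)$ are at most $R$. We record three properties.
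\begin{enumerate}[(1)]
\item All points of $S\pi\sigma$ and $H\sigma$ lie within $2R$ of every $F_j$. The tuples of $H\sigma$ satisfy $\tau_{d-1}\leq\tau_{d-1}(\sigma)+R$. Both assertions follow from convexity.
\item The sum of the defects of the tuples of $S\pi\sigma$ and $H\sigma$, with multiplicities, is $O(\eps(\sigma;F_\bu))$. This follows from the weighted estimates.
\item On the tuples of $S\pi\sigma$, the gauge $\tau_{d-1}$ is bounded in terms of $R$. Indeed, on the convex hull of such a tuple, $\phi$ equals a single $\ell_{j,\lambda}$ and varies by at most $1$. There, $\|\xi_{F_j}-\xi_{F_0}\|_x$ is comparable to $e^{\phi(x)}$. So it is positive and varies by a bounded factor. By Lemma~\ref{lem:regular} the hull contains no $T$-regular segment, for some $T$ depending only on $R$, and Lemma~\ref{lem:wide} applies.
\end{enumerate}
For $f\in J^\flat$, define $(S\pi)^*f$ and $H^*f$ by evaluating $f(\,\cdot\,;F_\bu)$ on $S\pi\sigma$ and on $H\sigma$. When all the $F_j$ are parallel, set both equal to zero, as $f$ is. By (1) and (2), $H^*$ preserves $J$ and $J^\flat$. By (1), (2) and (3), $(S\pi)^*$ maps $J^\flat$ into $J$. Thus $H^*$ contracts the quotient.

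\medskip\noindent\emph{Step 5: conclusion.}

Consider the maps
\[
C^\flat_\Lip/C_\Lip\ \xrightarrow{\ \iota\ }\ D^\flat/D\ \lra\ B^\flat/B\ \xrightarrow{\ \kappa\ }\ L^\flat/L.
\]
The composition of the first two is a quasi-isomorphism by Lemma~\ref{lem:smooth} and Step~1. The composition of the last two is one by Steps~3 and~4. So the middle map is both surjective and injective in cohomology, and all three maps are quasi-isomorphisms. By Steps~1 and~2, so is the restriction map $C^\flat/C\to L^\flat/L$.\qed

\section{The Levi complex}\label{sec:levi}

We need one combinatorial lemma in order to assemble the layers of~\eqref{eq:filtration}.

\begin{lem}\label{lem:exact}
Let $0\neq V\in\sL$ and $p\geq0$. With the simplicial coboundary, the sequence
\[
0\lra C^{\flat,p}(V)\lra\bigoplus_{U_0\sn V}C^p(U_0,V)\lra\bigoplus_{U_0\sn U_1\sn V}C^p(U_0,V)\lra\cdots
\]
is exact.
\end{lem}

\begin{proof}
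The poset $\sP=\{U\in\sL:U\sn V\}$ is closed under intersections. Given an enumeration $U^1,U^2,\ldots$ of $\sP$, put
\[
\sP_i=\{U\in\sP:U\supseteq U^1\cap\cdots\cap U^i\}.
\]
These subposets increase to $\sP$ and each has a least element. Their augmented chain complexes thus form a flag of acyclic complexes of vector spaces. Choose, for each enumeration, a contraction that preserves this flag.

Given a tuple $\sigma$ in $X_V$, enumerate $\sP$ by increasing values of $\rho_U(\sigma)$, breaking ties by a fixed order. Let $s_\sigma$ be the corresponding contraction. It is a $G_V$-invariant Borel function of $\sigma$ with finitely many values. By~\eqref{eq:product}, $\rho_{U\cap U'}$ is at most a constant times $\max(\rho_U,\rho_{U'})$. Hence $\rho_U(\sigma)=O(\rho_{U^i}(\sigma))$ for all $U\in\sP_i$.

A chain with least term $U_0=U^i$ lies in $\sP_i$. So its image under $s_\sigma$ involves only subspaces $U$ with $\rho_U(\sigma)=O(\rho_{U_0}(\sigma))$. Likewise, the image of the empty chain involves only $U\in\sP_1$, for which $\rho_U(\sigma)\leq\rho^\flat(\sigma)$. Applying the transpose of $s_\sigma$ at each $\sigma$ therefore respects all the boundedness conditions, and contracts the sequence.
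\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:Lie}]
For $0\leq d\leq r$, let $M_d$ be the total complex of
\[
M_d^{j,p}=\Big(\bigoplus_{\substack{V_0\sn\cdots\sn V_j\\ \dim V_j\leq d}}C^p(V_0,V_j)\Big)^W,
\]
where the differential in $j$ is given by~\eqref{eq:dE}. Restricting a cochain to each $X_V$ defines a cochain map $C_d\to M_d$ with values in the column $j=0$. We prove by induction on $d$ that it is a quasi-isomorphism. For $d=0$ it is the identity.

Let $d\geq1$. Define $M_d^\flat$ by enlarging, in the column $j=0$, each summand $C(V,V)$ with $\dim V=d$ to $C^\flat(V)$. This is still a complex, because $C^\flat(V)\se C(U,V)$ for $U\sn V$. We have $M_d^\flat/M_d=L^\flat/L$, and restriction maps $C_{d-1}$ to $M_d^\flat$.

Forgetting the chains with $\dim V_j=d$ gives a surjection $M_d^\flat\to M_{d-1}$. Each row of its kernel is the $W$-invariant part of a sum of the sequences in Lemma~\ref{lem:exact}. So this surjection is a quasi-isomorphism. By the inductive hypothesis, $C_{d-1}\to M_d^\flat$ is then a quasi-isomorphism. Theorem~\ref{thm:excision} and the five lemma now show that $C_d\to M_d$ is one too.

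Together with Theorem~\ref{thm:flatmates} and Lemma~\ref{lem:vanEst}, we obtain quasi-isomorphisms
\begin{equation}\label{eq:zigzag}
C_b\ \xrightarrow{\ \text{restriction}\ }\ M_r\ \xleftarrow{\ \text{integration}\ }\ E,
\end{equation}
where $E$ has zero differential in the index $m$. This gives the formula. Evaluation at the chain $V_0=0$ is a cochain map $M_r\to C(0,0)=C_0$, and its composition with restriction is the inclusion $C_b\se C_0$. This identifies the comparison map.

Finally, a chain $V_0\sn\cdots\sn V_j$ gives strictly decreasing spaces $X_{V_i}$. So $\dim X_{V_j}\leq\dim X-j$, and $E^{j,m}=0$ for $j+m>\dim X$.
\end{proof}

\section{Comparison and vanishing theorems}\label{sec:comparison}

\subsection{Splitting the Levi complex}
Put $\sH^q(V)=\Omega^q(V,V)=\hc^q(G_V/A_V)$. These are the $K_V$-invariant $q$-forms on $\fp_V$ that are annihilated by contraction with $V$. We have $\sH^q(0)=\hc^q(G)$, and $\sH^q(\fa)=0$ for $q>0$. Also $\sH^1(V)=0$, since $X_V/A_V$ has no Euclidean factor.

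\begin{lem}\label{lem:basic}
For $U\se V$ in $\sL$, restriction from $\fp_U$ to $\fp_V$ maps $\sH^q(U)$ into $\sH^q(V)$.
\end{lem}

\begin{proof}
View $\omega\in\sH^q(U)$ as a closed invariant form on $X_U$. We must show that the contraction $i_Z\omega$ vanishes on $X_V$ for $Z\in V\cap U^\perp$. Such a $Z$ lies in the semisimple algebra $\fs=[\fg_U,\fg_U]$, whose elements we regard as Killing fields.

Cartan's formula gives $d(i_Yi_{Y'}\omega)=\pm i_{[Y,Y']}\omega$ for $Y,Y'\in\fs$. By semisimplicity, the bracket $\bigwedge^2\fs\to\fs$ has a $\fg_U$-equivariant section. Applying it to $Z$, we get $i_Z\omega=d\beta$ for a form $\beta$ that is invariant under the centraliser of $Z$ in $\fg_U$, hence under $\fg_V$. The restriction of $\beta$ to the symmetric space $X_V$ is thus invariant under the identity component of $G_V$, and so it is closed.
\end{proof}

Identify $\fa$ with its dual. By~\eqref{eq:product},
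\[
\Omega^m(U,V)=\bigoplus_{p+q=m}{\textstyle\bigwedge^p}(V\cap U^\perp)\otimes\sH^q(V).
\]
By Lemma~\ref{lem:basic}, the restriction maps respect this decomposition. They act by inclusion on the first factor and by restriction on the second. Hence $E^{\bu,m}=\bigoplus_{p+q=m}E^\bu_{p,q}$ as complexes, and $\hh^j(E_{p,q})$ contributes to $\hcb^{j+p+q}(G)$.

A \textbf{linear family} of degree $q$ is a $W$-equivariant family of linear maps $\eta_V\colon V\to\sH^q(V)$, for $V\in\sL$, such that
\[
\eta_V(Z)=\eta_U(Z)|_{\fp_V}\qquad\text{whenever } Z\in U\se V.
\]

\begin{prop}\label{prop:kernel}
The comparison map is onto, and its kernel in degree $n$ is
\[
\bigoplus_{\substack{j+p+q=n\\ j\geq1,\ p\geq1,\ q\geq2}}\hh^j(E_{p,q}).
\]
Moreover, $\hh^1(E_{1,q})$ is isomorphic to the space of linear families of degree $q$.
\end{prop}

\begin{proof}
For $p=0$, the coefficient $\sH^q(V_j)$ depends only on the last term of the chain. Prefixing the least element $0$ to chains is then a homotopy. It shows that the cohomology of $E_{0,q}$ is concentrated in $j=0$, and that evaluation at $V_0=0$ identifies it with $\sH^q(0)=\hc^q(G)$. So the comparison map is onto, and its kernel is the sum of the terms with $p\geq1$.

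Let $p\geq1$. Then $E^0_{p,q}=0$ and $E_{p,1}=0$. We claim that $E_{p,0}$ is acyclic. The reflections in the roots vanishing on $V_j$ fix the whole chain $V_0\sn\cdots\sn V_j$, and these roots span $V_j^\perp\se\fa$. An element of $\bigwedge^p\fa$ that is invariant under a reflection is annihilated by contraction with its root. Consequently
\[
E^j_{p,0}=\Big(\bigoplus_{V_0\sn\cdots\sn V_j}{\textstyle\bigwedge^p}(V_j\cap V_0^\perp)\Big)^W=\Big(\bigoplus_{V_0\sn\cdots\sn V_j}{\textstyle\bigwedge^p}V_0^\perp\Big)^W.
\]
On the right, the coefficient depends only on the first term. Appending the greatest element $\fa$ to chains shows that the cohomology is $\bigwedge^p\fa^\perp=0$. This proves the claim.

Finally, $\hh^1(E_{1,q})$ is the space of $1$-cocycles, since $E^0_{1,q}=0$. A $1$-cochain is an equivariant family of linear maps $c(U,V)\colon V\to\sH^q(V)$ that vanish on $U$. Put $\eta_V=c(0,V)$ and $\eta_0=0$. The cocycle identity on the chains $0\sn U\sn V$ reads
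\[
c(U,V)(Z)=\eta_V(Z)-\eta_U(\mathrm{pr}_UZ)|_{\fp_V},
\]
where $\mathrm{pr}_U$ is the orthogonal projection. This expression vanishes on $U$ exactly when $\eta$ is a linear family. Conversely, for any linear family it defines a cocycle.
\end{proof}

\begin{prop}\label{prop:two}
Every linear family of degree two is zero.
\end{prop}

\begin{proof}
Suppose that $\omega=\eta_U(Z)\neq0$. Every vector of $\fp_U$ is $K_U$-conjugate into $\fa$, and $\omega|_\fa=0$. So $\omega(H,Y)\neq0$ for some $H\in\fa$ and some $Y\in\fp\cap(\fg_\alpha+\fg_{-\alpha})$, where $\alpha$ is a root vanishing on $U$. Put $V=\ker\alpha$. Since $\omega|_{\fp_V}$ is annihilated by $V$, we may take $H=\alpha^\vee$. Thus
\[
\lambda(Z')=\eta_V(Z')(\alpha^\vee,Y)
\]
is a non-zero linear form on $V$.

For a root $\beta$, let $n_\beta\in N_K(\fa)$ be the representative of the reflection $s_\beta$ coming from an $\mathfrak{sl}_2$-triple for $\beta$. Its square lies in $Z_K(\fa)\se K_V$ and acts on $\fg_{\pm\alpha}$ by $(-1)^{\langle\alpha,\beta^\vee\rangle}$. Since $\lambda\neq0$, all the integers $\langle\alpha,\beta^\vee\rangle$ must be even.

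Let $\beta$ be orthogonal to $\alpha$. Then $\alpha\pm\beta$ is not a root, for otherwise $\langle\alpha,(\alpha\pm\beta)^\vee\rangle$ would lie strictly between $0$ and $2$. Hence $n_\beta$ fixes $Y$ and $\alpha^\vee$. By equivariance $\lambda\circ s_\beta=\lambda$, so $\lambda(\beta^\vee)=0$.

If $\beta$ is neither orthogonal nor proportional to $\alpha$, evenness forces $\langle\alpha,\beta^\vee\rangle=\pm2$ and $\langle\beta,\alpha^\vee\rangle=\pm1$. Then $s_\beta\alpha=\alpha\mp2\beta$ is a root orthogonal to $\alpha$. So all roots lie in the span of $\alpha$ and of the roots orthogonal to it. The coroots of the latter therefore span $V$. Thus $\lambda=0$, a contradiction.
\end{proof}

\subsection{Lie groups}

\begin{proof}[Proof of Theorem~\ref{ithm:comparison}]
Part~(i) is in Proposition~\ref{prop:kernel}. By the same proposition, the kernel is zero for $n\leq3$, and for $n=4$ it is the space of linear families of degree two. So~(ii) follows from Proposition~\ref{prop:two}.

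\smallskip
For~(iii), suppose first that the non-compact simple factors have rank one, and let $\fa_i$ be their Cartan subspaces. Every $V\in\sL$ is a sum of some of these lines. If $\fa_i\se V_j$, the reflection in the $i$th factor fixes the chain $V_0\sn\cdots\sn V_j$ and acts trivially on $\sH^q(V_j)$. It negates $\fa_i$ and fixes the other lines. These reflections have no common non-zero invariant in $\bigwedge^pV_j$ for $p\geq1$. So $E_{p,q}=0$ for $p\geq1$.

Next let $G$ have rank two. Since $\sH^q(\fa)=0$ for $q>0$, only the chains $0\sn V$ with $V$ a line contribute to the kernel. In degree $n\geq3$, the kernel is therefore
\begin{equation}\label{eq:ranktwo}
\Big(\bigoplus_{\dim V=1}V\otimes\sH^{n-2}(V)\Big)^W.
\end{equation}
For $\SL_3(\RR)$, the space $X_V/A_V$ is the hyperbolic plane, and $K_V\cong\mathbf O(2)$ does not preserve its orientation. So~\eqref{eq:ranktwo} vanishes, which completes~(iii).

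For $\SL_3(\CC)$, the space $X_V/A_V$ is hyperbolic $3$-space and $K_V\cong\mathbf U(2)$. In positive degrees, $\sH^\bu(V)$ is spanned by the volume form. The three lines $V$ form one $W$-orbit, and the stabiliser of $V$ is represented in $K_V$, so it acts trivially. Hence~\eqref{eq:ranktwo} is a line for $n=5$ and is zero otherwise. As $\hc^\bu(\SL_3(\CC))=\hh^\bu(\mathbf{SU}(3))$, this proves~\eqref{eq:SL3}.

\smallskip
For~(iv), let $G=\SL_d(\CC)$ or $\SL_d(\RR)$, with $\fa$ diagonal. An element $V\in\sL$ corresponds to a partition of the coordinates into blocks. It consists of the traceless block-scalar matrices, and $\fp_V$ of the traceless block-diagonal Hermitian (or symmetric) matrices. Take $q=3$ in the complex case and $q=5$ in the real case, and put
\[
\eta_V(Z)(Y_1,\ldots,Y_q)=\sum_{\pi\in S_q}\sgn(\pi)\tr\big(ZY_{\pi(1)}\cdots Y_{\pi(q)}\big).
\]
In the complex case, multiply this by $\sqrt{-1}$ to make it real.

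Let $\beta_q$ be the form given by the same expression without $Z$. Then $\eta_V(Z)$ is the sum, over the blocks, of the eigenvalue of $Z$ times $\beta_q$ of that block. The form $\beta_q$ vanishes when one argument is scalar, because the alternated trace of an even positive number of matrices is zero. So $\eta_V(Z)\in\sH^q(V)$, and $\eta$ is a linear family.

The form $\beta_3$ is non-zero on the three Pauli matrices. With matrix units $e_{ab}$, a direct computation gives
\[
\beta_5(e_{11},\,e_{22},\,e_{12}+e_{21},\,e_{23}+e_{32},\,e_{13}+e_{31})=-10.
\]
So $\eta\neq0$ as soon as there is a proper block of size $2$ in the complex case, or of size $3$ in the real case. By Proposition~\ref{prop:kernel}, $\eta$ then gives a non-zero element of the kernel in degree $q+2$.
\end{proof}

\subsection{Algebraic and arithmetic groups}

\begin{proof}[Proof of Theorem~\ref{ithm:algebraic}]
If $k$ is non-Archimedean, then $\hcb^n(\GG(k))=0$ for all $n>0$ by~\cite{Flatmates}. Otherwise $H=\GG(k)$ is a real Lie group with finitely many components. The quotient $G$ of $H^0$ by its amenable radical is connected and semisimple with trivial centre. Bounded cohomology is unchanged on dividing by a closed amenable normal subgroup. Restriction to an open normal subgroup of finite index is an isomorphism onto the invariants~\cite[Ch.~8]{MonodBook}. Hence
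\[
\hcb^n(H)\cong\hcb^n(G)^{H/H^0},
\]
and Theorem~\ref{ithm:Lie} applies, with $\dim X\leq\dim H$.
\end{proof}

This proof also computes $\hcb^n(H)$. Every element of $H/H^0$ is represented by an automorphism of $G$ preserving $K$ and $\fa$, and the maps~\eqref{eq:zigzag} commute with such automorphisms. So one simply takes invariants in the cohomology of the Levi complex.

\begin{proof}[Proof of Corollary~\ref{icor:discrete}]
The compact duals for $\SL_2(\RR)$ and $\SL_3(\RR)$ are rational homology spheres of dimensions $2$ and $5$. So~(i) follows from~\eqref{eq:invariance} and Theorem~\ref{ithm:comparison}(iii). Restriction to a lattice is injective in bounded cohomology~\cite[\S8.6]{MonodBook} and commutes with the comparison maps. So~(ii) follows from Theorem~\ref{ithm:comparison}(iv).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} H.-J. Baues and G. Wirsching, \emph{Cohomology of small categories}, J. Pure Appl. Algebra \textbf{38} (1985), 187--211.

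\bibitem{Borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{Bucher} M. Bucher-Karlsson, \emph{Finiteness properties of characteristic classes of flat bundles}, Enseign. Math. \textbf{53} (2007), 33--66.

\bibitem{BucherMonod} M. Bucher and N. Monod, \emph{The bounded cohomology of $\SL_2$ over local fields and $S$-arithmetic groups}, Int. Math. Res. Not. (2019); arXiv:1609.05013.

\bibitem{BS} M. Bucher and A. Savini, \emph{Continuous cochains on Furstenberg boundaries and injectivity of the comparison map}, arXiv:2510.05333.

\bibitem{BM99} M. Burger and N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. \textbf{1} (1999), 199--235.

\bibitem{CRH} P. D. Carrasco and F. Rodriguez-Hertz, \emph{Thermodynamic formalism for quasimorphisms: lattices in higher rank semisimple Lie groups}, arXiv:2603.28535.

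\bibitem{Mengual} C. De la Cruz Mengual, \emph{The degree-three bounded cohomology of complex Lie groups of classical type}, arXiv:2304.00607.

\bibitem{Dupont76} J. L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology \textbf{15} (1976), 233--245.

\bibitem{Dupont79} J. L. Dupont, \emph{Bounds for characteristic numbers of flat bundles}, Algebraic topology, Aarhus 1978, Lecture Notes in Math. 763, Springer, 1979, 109--119.

\bibitem{Goncharov} A. B. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. \textbf{114} (1995), 197--318.

\bibitem{Gromov} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982), 5--99.

\bibitem{GCQ} S. Gu, Y. Cheng and W. Qi, \emph{The fourth continuous bounded cohomology of the complex symplectic group}, arXiv:2609.16848.

\bibitem{Guichardet} A. Guichardet, \emph{Cohomologie des groupes topologiques et des alg\`ebres de Lie}, CEDIC, Paris, 1980.

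\bibitem{HO12} T. Hartnick and A. Ott, \emph{Surjectivity of the comparison map in bounded cohomology for Hermitian Lie groups}, Int. Math. Res. Not. (2012); arXiv:0905.3395.

\bibitem{HO15} T. Hartnick and A. Ott, \emph{Bounded cohomology via partial differential equations, I}, Geom. Topol. \textbf{19} (2015), 3603--3643.

\bibitem{IY} H. Inoue and K. Yano, \emph{The Gromov invariant of negatively curved manifolds}, Topology \textbf{21} (1982), 83--89.

\bibitem{Kassel} F. Kassel, \emph{Proper actions on corank-one reductive homogeneous spaces}, J. Lie Theory \textbf{18} (2008), 961--978.

\bibitem{Knapp} A. W. Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem{LW} J.-F. Lafont and S. Wang, \emph{Barycentric straightening and bounded cohomology}, J. Eur. Math. Soc. \textbf{21} (2019), 381--403.

\bibitem{MonodBook} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

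\bibitem{MonodICM} N. Monod, \emph{An invitation to bounded cohomology}, International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., 2006, 1183--1211.

\bibitem{MonodVT} N. Monod, \emph{On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products}, J. Reine Angew. Math. \textbf{640} (2010), 167--202.

\bibitem{Flatmates} N. Monod, \emph{Flatmates and the bounded cohomology of algebraic groups}, arXiv:2407.01709.

\end{thebibliography}

\end{document}
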